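\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Si}{\operatorname{Si}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{Noncommutative double recurrence theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a pointwise double recurrence theorem for von Neumann algebras. If $\alpha$ and $\beta$ are commuting trace preserving automorphisms of a semi-finite von Neumann algebra, then the averages $\frac1N\sum_{r<N}\alpha^r(a)\beta^r(b)$ converge bilaterally almost uniformly for all $a,b\in L^2$, and almost uniformly if $a$ is bounded. No ergodicity is assumed, so this also answers a question on norm convergence left open by Austin, Eisner and Tao. The theorem follows from a jump inequality with the optimal exponent. Its proof is elementary and rests on the submodularity of the logarithm of the determinant. We also give versions for noncommutative symmetric spaces and for the ergodic bilinear Hilbert transform.
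\end{abstract}

\maketitle

\section{Introduction}

Multiple ergodic averages are a common thread of ergodic theory, additive combinatorics and harmonic analysis. The first case beyond Birkhoff's theorem is that of the double averages
$$\frac1N\sum_{r=0}^{N-1}f(S^r\omega)\,g(T^r\omega),$$
where $S$ and $T$ are commuting measure preserving transformations. They underlie Roth's theorem on progressions of length three, and their pointwise behaviour is tied to the bilinear and triangular Hilbert transforms.

The subject starts with Furstenberg \cite{Fur}, who proved convergence in $L^2$ for $T=S^2$. Conze and Lesigne \cite{CL} extended this to all commuting pairs. Bourgain's double recurrence theorem \cite{Bou} gives almost everywhere convergence when $S$ and $T$ are powers of one transformation, and Demeter \cite{Dem} proved the companion result for the ergodic bilinear Hilbert transform. For general commuting pairs, Durcik, Kova\v{c}, \v{S}kreb and Thiele \cite{DKST} found a sharp bound for the variation in norm. Pointwise maximal and variational estimates for the triangular Hilbert transform were obtained only very recently \cite{OA1,OA2}.

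In noncommutative ergodic theory the measure space is replaced by a von Neumann algebra $\cM$ with a trace, and almost everywhere convergence by almost uniform convergence. Single averages are well understood. The individual ergodic theorem is due to Lance \cite{Lan} and Yeadon \cite{Yea}, the maximal inequality in $L^p$ to Junge and Xu \cite{JX}, and its extension to symmetric spaces by a Boyd-type interpolation theorem to Dirksen \cite{Dir}. Polynomial iterates are treated in \cite{HLRW}. Much less is known about the double averages
\begin{equation}\label{eq:MN}
M_N(a,b)=\frac1N\sum_{r=0}^{N-1}\alpha^r(a)\beta^r(b)
\end{equation}
of two commuting trace preserving automorphisms. Their study was begun in \cite{NSZ}. Austin, Eisner and Tao \cite{AET} proved convergence in $L^2$ for $\beta=\alpha^2$ if $\alpha$ is ergodic, and left the non-ergodic case open. They also showed that averages with three or more factors can diverge. So \eqref{eq:MN} is the only multiple average for which a general theorem can be expected. Banach space valued time-frequency analysis does not provide one, as the results of \cite{DLMV} exclude H\"older triples of noncommutative $L^p$-spaces.

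The purpose of this paper is to prove the pointwise theorem for \eqref{eq:MN}, for an arbitrary commuting pair and without ergodicity. By Theorem~\ref{thm:main}, the averages $M_N(a,b)$ converge bilaterally almost uniformly for all $a,b\in L^2(\cM)$, and almost uniformly if $a$ is bounded. The result is quantitative. We show in Theorem~\ref{thm:jump} that for contractions $a,b$ and every $\lambda>0$ there is a sequence $(y_N)$ in $\cM$ with
\begin{equation}\label{eq:jump}
\sup_N\|M_N(a,b)-y_N\|_\infty\le\lambda,\qquad
\sum_N\|y_{N+1}-y_N\|_1\le\frac C\lambda\big(\|a\|_2^2+\|b\|_2^2\big),
\end{equation}
where $C$ is an absolute constant. If $\cM$ is commutative, this says that the expected number of jumps larger than $3\lambda$ is $O(\lambda^{-2})$. The exponent cannot be improved. Writing a jump inequality as an interpolation estimate goes back to Pisier and Xu \cite{PX} (see also \cite{MSZ}), and has the advantage that no stopping times appear.

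We pass to the crossed product, where \eqref{eq:MN} becomes an average of products $U^raV^rbW^r$ with three unitaries, and cut $a$ and $b$ into blocks along the spectra of these unitaries. The proof then rests on two observations. The first is that the functional
$$g(x)=\tau\big(x-\log(1+x)\big)$$
gives an energy which is monotone under dyadic refinement of the blocks. Its increments control the overlap between the blocks of $a$ and those of $b$. The second is that this energy is Lipschitz for the norm of $L^1(\cM)$ on bounded sets. We can therefore test the averages against an operator which changes from one scale to the next. This is what turns a norm estimate into a pointwise one. The same argument applies to the ergodic bilinear Hilbert transform. Combined with \cite{Dir}, it also gives the double recurrence theorem in noncommutative symmetric spaces.

Several ingredients come from earlier work. Telescoping a quadratic trace functional is the method of \cite{Kov} and \cite{DKST}. As far as we know, the idea of using a non-polynomial trace functional, together with a mixed trace inequality such as Lemma~\ref{lem:mixed}, is due to the work \cite{OA1,OA2} on the scalar triangular Hilbert transform. The separation of long and short variation is standard \cite{JSW}, and the submodularity of the log-determinant is classical. No result of these papers is used in the proofs. For commutative $\cM$ our theorem contains Bourgain's, as well as almost everywhere convergence for two commuting transformations. In view of \cite{OA2} we make no claim of priority for the latter.

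Section~\ref{sec:prel} contains preliminaries. The two observations are proved in Section~\ref{sec:energy} and the jump inequality in Section~\ref{sec:jump}. The last two sections contain the ergodic theorems.

\section{Almost uniform convergence and jumps}\label{sec:prel}

Throughout, $\cM$ is a von Neumann algebra with a normal, semi-finite, faithful trace $\tau$. We write $S(\tau)$ for the algebra of $\tau$-measurable operators, $d(v;x)=\tau(1_{(v,\infty)}(|x|))$ for the distribution function, and $\|\cdot\|_p$ for the norm of $L^p=L^p(\cM)$. See \cite{FK} for these notions. A \emph{contraction} is an element of the unit ball of $\cM$. The constants implicit in $\lesssim$ are absolute unless indicated. We often use the Cauchy-Schwarz inequality
\begin{equation}\label{eq:CS}
\Big\|\sum_ix_iy_i\Big\|_\infty\le\Big\|\sum_ix_ix_i^*\Big\|_\infty^{1/2}\Big\|\sum_iy_i^*y_i\Big\|_\infty^{1/2}.
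\end{equation}

\subsection{Almost uniform convergence}

A sequence $(x_N)$ in $S(\tau)$ converges to $x$ \emph{almost uniformly} (a.u.) if for every $\varepsilon>0$ there is a projection $e$ with $\tau(1-e)<\varepsilon$ and $\|(x_N-x)e\|_\infty\to0$. It converges \emph{bilaterally almost uniformly} (b.a.u.) if the same holds with $e(x_N-x)e$. It suffices to check the corresponding Cauchy conditions. Indeed, they imply that $(x_N)$ is Cauchy in measure, $S(\tau)$ is complete, and the balls of $\cM$ are closed in measure. We need the following maximal inequality.

\begin{theorem}[\cite{Yea}]\label{thm:Yeadon}
Let $\alpha$ be a trace preserving automorphism of $\cM$, let $x\in L^1$ be positive and let $v>0$. Then there is a projection $e$ with $\tau(1-e)\lesssim v^{-1}\|x\|_1$ and $\|\frac1N\sum_{r<N}e\alpha^r(x)e\|_\infty\le v$ for all $N$.
\end{theorem}

\subsection{The jump functional}

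Let $s>0$. Contractions $c_1,\dots,c_m$ are called \emph{$s$-admissible} if
$$\sum_{i=0}^m\|c_{i+1}-c_i\|_1\le s,\qquad\text{where }c_0=c_{m+1}=0.$$
For a function $x=(x_t)$ from a subset of $\R$ into $\cM$ we put
$$K_s(x)=\sup\Big|\sum_{i=1}^m\tau\big((x_{t_i}-x_{t_{i-1}})c_i\big)\Big|=\sup\Big|\sum_{i=0}^m\tau\big(x_{t_i}(c_i-c_{i+1})\big)\Big|.$$
The supremum runs over all $t_0<\dots<t_m$ and all $s$-admissible sequences. Clearly $K_s$ is a seminorm with values in $[0,\infty]$, and it vanishes on constants. It does not increase under restriction or increasing changes of the parameter. It is lower semicontinuous for pointwise convergence in $\|\cdot\|_\infty$ or $\|\cdot\|_2$. Moreover,
\begin{equation}\label{eq:trivial}
K_s(x)\le s\sup_t\|x_t\|_\infty,\qquad K_s(x)\le\sup_{t_0<\dots<t_m}\sum_i\|x_{t_i}-x_{t_{i-1}}\|_1.
\end{equation}
The next lemma identifies $K_s$ as a $K$-functional.

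\begin{lemma}\label{lem:primal}
Let $(x_N)_{N\ge1}$ be a sequence in $L^1\cap\cM$ with $K_s(x)<\infty$. Then there is a sequence $(y_N)$ in $\cM$ such that
$$\sum_N\|y_{N+1}-y_N\|_1+s\sup_N\|x_N-y_N\|_\infty\le K_s(x).$$
\end{lemma}

\begin{proof}
Fix $m$ and define a seminorm on $D=(L^1\cap\cM)^{m+1}$ by
$$p(z)=\inf_{y\in D}\Big\{\sum_{i=1}^m\|y_i-y_{i-1}\|_1+s\max_{0\le i\le m}\|z_i-y_i\|_\infty\Big\}.$$
By the Hahn-Banach theorem there is a linear functional $F$ with $|F|\le p$ which agrees with $p$ at $(x_1,\dots,x_{m+1})$. Since $|F(z)|\le\sum_i\|z_i-z_{i-1}\|_1$, we have $F(z)=\sum_i\tau((z_i-z_{i-1})c_i)$ for some contractions $c_i$. Since $|F(z)|\le s\max_i\|z_i\|_\infty$, they are $s$-admissible. Hence $p(x_1,\dots,x_{m+1})\le K_s(x)$.

For each $m$ choose $y$ attaining this infimum up to $1/m$. Each coordinate stays bounded in $\cM$ as $m\to\infty$. Both norms are weak$^*$ lower semicontinuous, so a coordinatewise weak$^*$ cluster point has the desired property.
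\end{proof}

\begin{lemma}\label{lem:conv}
Let $(x_N)$ be a sequence in $\cM$. Suppose that for every $0<\lambda\le1$ there is a sequence $(y_N)$ with $\sup_N\|x_N-y_N\|_\infty\le\lambda$ and $\sum_N\|y_{N+1}-y_N\|_1<\infty$. Then $(x_N)$ converges b.a.u. If $(x_N)$ is bounded in $\cM$, then it converges a.u.
\end{lemma}

\begin{proof}
Fix $\lambda$ and $\delta>0$. For $N\ge N_0$ put $d_N=y_{N+1}-y_N$ and $z_N=y_N-y_{N_0}$. Let $w=\sum_{N\ge N_0}(|d_N|+|d_N^*|)$ and $e=1_{[0,\lambda]}(w)$. If $N_0$ is large, then $\tau(1-e)\le\lambda^{-1}\tau(w)<\delta$. Write $d_N=|d_N^*|^{1/2}u_N|d_N|^{1/2}$ with a partial isometry $u_N$. Then \eqref{eq:CS} gives $\|ez_Ne\|_\infty\le\lambda$, so $\|e(x_N-x_{N_0})e\|_\infty\le3\lambda$.

If $(x_N)$ is bounded, then so is $(z_N)$, and we take instead
$$w=\sum_{N\ge N_0}|z_{N+1}^*z_{N+1}-z_N^*z_N|,\qquad e=1_{[0,\lambda^2]}(w).$$
Again $\tau(1-e)<\delta$ for large $N_0$. Since $z_N^*z_N\le w$, we get $\|(x_N-x_{N_0})e\|_\infty\le3\lambda$. In both cases it remains to take $\lambda=2^{-i}$ and $\delta=2^{-i}\varepsilon$ for $i\ge1$, and to form the infimum of the projections.
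\end{proof}

Our last preliminary result bounds $K_s$ for piecewise smooth functions.

\begin{lemma}\label{lem:smooth}
Let $(\Omega_k)$ be disjoint bounded intervals. Suppose that $x$ vanishes outside their union, and on each $\Omega_k$ is the restriction of a $C^1$ function with values in $L^2\cap\cM$. Put
$$S_0(x)^2=\sum_k\frac1{|\Omega_k|}\int_{\Omega_k}\|x_t\|_2^2\,dt,\qquad S_1(x)^2=\sum_k|\Omega_k|\int_{\Omega_k}\|x_t'\|_2^2\,dt.$$
If these are finite, then $K_s(x)\lesssim\sqrt s\,\big(S_0(x)+\sqrt{S_0(x)S_1(x)}\big)$.
\end{lemma}

\begin{proof}
Consider first a step function $y=\sum_\omega1_\omega y_\omega$ with disjoint intervals $\omega$. Given an $s$-admissible sequence, let $d_\omega=\sum_{t_i\in\omega}(c_i-c_{i+1})$. This sum telescopes, so $\|d_\omega\|_\infty\le2$. Also $\sum_\omega\|d_\omega\|_1\le s$. Hence $\sum_\omega\|d_\omega\|_2^2\le2s$ and
\begin{equation}\label{eq:step}
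K_s(y)\le\sqrt{2s}\,\Big(\sum_\omega\|y_\omega\|_2^2\Big)^{1/2}.
\end{equation}
Now divide each $\Omega_k$ into $2^l$ equal intervals, and let $x^{(l)}$ be obtained by averaging $x$ over them. Then $x^{(l)}\to x$ pointwise in $L^2$. The values $y_\omega$ of $x^{(l)}-x^{(l-1)}$ satisfy $\sum_\omega\|y_\omega\|_2^2\le2^lS_0(x)^2$. Each $\|y_\omega\|_2$ is at most the integral of $\|x'\|_2$ over the parent of $\omega$, so also $\sum_\omega\|y_\omega\|_2^2\le4\cdot2^{-l}S_1(x)^2$. Apply \eqref{eq:step} to $x^{(0)}$ and to these differences, and sum over $l\ge1$.
\end{proof}

\section{An energy for pairs of operators}\label{sec:energy}

In this section we prove the two observations mentioned in the introduction. They are Proposition~\ref{pro:energy} and Lemma~\ref{lem:lip}. Let $\cP$ be the positive cone of $L^1\cap\cM$, and put
$$\phi(u)=\frac u{1+u}\quad(u\ge0),\qquad g(x)=\tau\big(x-\log(1+x)\big)\quad(x\in\cP).$$
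The function $\phi$ is operator monotone. We have $0\le g(x)\le\tau(x)$ and $g(z^*z)=g(zz^*)$. If $(x_t)$ is a path in $\cP$ which is $C^1$ in $L^1\cap\cM$, then
\begin{equation}\label{eq:deriv}
\frac d{dt}\tau\big(\log(1+x_t)\big)=\tau\big((1+x_t)^{-1}x_t'\big),\qquad\frac d{dt}g(x_t)=\tau\big(\phi(x_t)x_t'\big).
\end{equation}
This follows from the formula $\log(1+x)=\int_1^\infty(v^{-1}-(v+x)^{-1})\,dv$ and the resolvent identity.

\begin{lemma}\label{lem:g}
Let $x,y,z\in\cP$.
\begin{enumerate}
\item $g(x+y)+g(x+z)\le g(x+y+z)+g(x)$. In particular, $g(y)+g(z)\le g(y+z)$.
\item If $x=x_1+x_2$ and $y=y_1+y_2$ with $x_i,y_j\in\cP$, then
$$\sum_{i,j=1}^2g(x_i+y_j)\le g(x+y)+g(x)+g(y).$$
\item If $e_1,\dots,e_m$ are projections with sum $1$, then $g(\sum_ie_ixe_i)\le g(x)$.
\item $\tau(\phi(x)\phi(y))\le g(x+y)-g(x)-g(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:deriv}, $g(x+z)-g(x)=\int_0^1\tau(\phi(x+tz)z)\,dt$. This is increasing in $x$, which proves (a). Part (b) is the sum of the following instances of (a):
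\begin{align*}
g(x_i+y_1)+g(x_i+y_2)&\le g(x_i+y)+g(x_i)\qquad(i=1,2),\\
g(x_1+y)+g(x_2+y)&\le g(x+y)+g(y),\\
g(x_1)+g(x_2)&\le g(x).
\end{align*}
For (c), note that $g(\sum_ie_ixe_i)=\sum_ig(e_ixe_i)=\sum_ig(x^{1/2}e_ix^{1/2})\le g(x)$.

To prove (d), let $f(x)=\tau(\log(1+x))$, $r=(1+y)^{-1/2}$ and $h=x^{1/2}\phi(y)x^{1/2}$. Since $\tau((1+y+tx)^{-1}x)=\tau((1+t\,rxr)^{-1}rxr)$, formula \eqref{eq:deriv} gives
$$f(x+y)-f(y)=f(rxr)=f(x^{1/2}r^2x^{1/2})=f(x-h).$$
The right side of (d) therefore equals
$$f(x)-f(x-h)=\int_0^1\tau\big((1+x-th)^{-1}h\big)\,dt\ge\tau\big((1+x)^{-1}h\big)=\tau\big(\phi(x)\phi(y)\big).\qedhere$$
\end{proof}

\subsection{Whitney cubes}

A \emph{dyadic interval of level} $k\ge0$ is a set $\Z\cap[2^ki,2^k(i+1))$. We call $i\in\Z$ its index. A \emph{cube} of level $k$ is a product $Q=I\times J\times L$ of three such intervals, and $\sigma(Q)$ is the sum of their indices. Its parent $\widehat Q$ is the cube of level $k+1$ which contains it. Note that
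$$2\sigma(\widehat Q)\le\sigma(Q)\le2\sigma(\widehat Q)+3.$$
We call $Q$ \emph{near} if $-3\le\sigma(Q)\le0$. The parent of a near cube is near. Let $\cN_k$ be the set of near cubes of level $k$. Let $\cW_k$ be the set of cubes of level $k$ which are not near but have a near parent. For a point $(\xi,\eta,\zeta)\in\Z^3$ we always write $\theta=\xi+\eta+\zeta$. We use three facts.

\smallskip
\noindent(W1) Any two sides of level $k$ can be completed to exactly four cubes of $\cN_k$, and to exactly four cubes of $\cW_k$.

\noindent(W2) On a cube of $\cW_k$, the sign of $\theta$ is constant and $2^k\le|\theta|\le6\cdot2^k$.

\noindent(W3) Every point with $\theta\notin\{-3,\dots,0\}$ lies in exactly one cube of $\bigcup_k\cW_k$.
\smallskip

For (W1), the parents of the two sides lie in four near cubes. These have eight children with the given sides, four of which are near. For (W2), note that $\sigma(Q)\in\{-6,-5,-4,1,2,3\}$ and $2^k\sigma(Q)\le\theta<2^k(\sigma(Q)+3)$. For (W3), note that every sufficiently large cube containing a given point is near.

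A \emph{resolution} is a family $(P_\xi)_{\xi\in\Z}$ of projections with sum $1$, only finitely many of which are non-zero. We put $P_I=\sum_{\xi\in I}P_\xi$. Fix three resolutions $P^0,P^1,P^2$. They need not commute with each other. For $Q=I\times J\times L$ and $a,b,c\in\cM$ define
$$a_Q=P^0_IaP^1_J,\qquad b_Q=P^1_JbP^2_L,\qquad c_Q=P^2_LcP^0_I.$$

\subsection{Monotonicity of the energy}

For $k\ge0$ let $E_k(x)=\sum_JP^1_JxP^1_J$, where $J$ runs over the intervals of level $k$. Put $E_k=E_0$ for $k<0$. Fix $a,b\in L^2\cap\cM$ and an integer $l\ge0$. For a cube $Q$ of level $k$ let
$$x_Q=E_{k-l}(a_Q^*a_Q),\qquad y_Q=E_{k-l}(b_Qb_Q^*),$$
and define the \emph{energy}
$$\cE_k(a,b)=\sum_{Q\in\cN_k}\big(g(x_Q+y_Q)+g(x_Q)+g(y_Q)\big).$$

\begin{proposition}\label{pro:energy}
For all $k\ge0$ we have $0\le\cE_k(a,b)\le8(\|a\|_2^2+\|b\|_2^2)$ and
\begin{equation}\label{eq:energy}
\sum_{Q\in\cW_k}\tau\big(\phi(x_Q)\phi(y_Q)\big)\le\cE_{k+1}(a,b)-\cE_k(a,b).
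\end{equation}
\end{proposition}

\begin{proof}
The first claim follows from $g(x)\le\tau(x)$ and (W1). Let $Q=I\times J\times L\in\cN_{k+1}$, with children $Q'=I'\times J'\times L'$. Put
$$x_{I'}=E_{k+1-l}(P^1_Ja^*P^0_{I'}aP^1_J),\qquad y_{L'}=E_{k+1-l}(P^1_JbP^2_{L'}b^*P^1_J).$$
Then $x_Q=\sum_{I'}x_{I'}$ and $y_Q=\sum_{L'}y_{L'}$. For fixed $I'$ and $L'$, the operator $E_{k-l}(x_{I'}+y_{L'})$ is the orthogonal sum over $J'$ of the operators $x_{Q'}+y_{Q'}$. By parts (c) and (b) of Lemma~\ref{lem:g},
$$\sum_{Q'}g(x_{Q'}+y_{Q'})\le\sum_{I',L'}g(x_{I'}+y_{L'})\le g(x_Q+y_Q)+g(x_Q)+g(y_Q).$$
Summing over $Q\in\cN_{k+1}$ gives
$$\sum_{Q\in\cW_k}g(x_Q+y_Q)+\sum_{Q\in\cN_k}g(x_Q+y_Q)\le\cE_{k+1}(a,b).$$
Each of $x_Q$ and $y_Q$ depends on only two sides of $Q$. By (W1), the sums of $g(x_Q)+g(y_Q)$ over $\cW_k$ and over $\cN_k$ are therefore equal. Hence
$$\sum_{Q\in\cW_k}\big(g(x_Q+y_Q)-g(x_Q)-g(y_Q)\big)\le\cE_{k+1}(a,b)-\cE_k(a,b),$$
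and we conclude with Lemma~\ref{lem:g}(d).
\end{proof}

\begin{corollary}\label{cor:square}
Let $a,b\in L^2$ be contractions and let $l\ge0$. Then
$$\sum_{k\ge0}\ \sum_{I\times J\times L\in\cW_k}\ \sum_{J'}\|P^0_IaP^1_{J'}bP^2_L\|_2^2\le32\big(\|a\|_2^2+\|b\|_2^2\big),$$
where $J'$ runs over the dyadic subintervals of $J$ of level $\max\{k-l,0\}$.
\end{corollary}

\begin{proof}
The inner sum equals $\tau(x_Qy_Q)$. As $x_Q$ and $y_Q$ are contractions, it is at most $4\tau(\phi(x_Q)\phi(y_Q))$. Now sum \eqref{eq:energy} over $k$.
\end{proof}

In the rest of this section $l=0$, so that $x_Q=a_Q^*a_Q$ and $y_Q=b_Qb_Q^*$.

\begin{lemma}\label{lem:lip}
Let $a\in L^2\cap\cM$ and $b,b'\in L^1\cap\cM$. Suppose that $\|a\|_\infty\le A$ and $\|b\|_\infty,\|b'\|_\infty\le B$. Then
$$|\cE_k(a,b)-\cE_k(a,b')|\le16B(A+B)\,\|b-b'\|_1.$$
\end{lemma}

\begin{proof}
By \eqref{eq:deriv}, the derivative of $\cE_k(a,\cdot)$ at $b$ in a direction $h$ is $2\operatorname{Re}\tau(h\Gamma)$, where
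$$\Gamma=\sum_{Q\in\cN_k}b_Q^*\,\phi(x_Q+y_Q)+\sum_{Q\in\cN_k}b_Q^*\,\phi(y_Q).$$
By (W1), $\sum_Qb_Q^*b_Q=4\sum_LP^2_Lb^*bP^2_L\le4B^2$. Since $\phi(u)^2\le u$, we also have
$$\sum_Q\phi(x_Q+y_Q)^2\le4E_k(a^*a+bb^*)\le4(A+B)^2,\qquad\sum_Q\phi(y_Q)^2\le4B^2.$$
So $\|\Gamma\|_\infty\le8B(A+B)$ by \eqref{eq:CS}. The same bound holds at every point of the segment from $b$ to $b'$.
\end{proof}

\begin{corollary}\label{cor:moving}
Let $a\in L^2\cap\cM$ with $\|a\|_\infty\le A$. Let $(b_k)_{k\ge0}$ be a finitely supported sequence in $L^1\cap\cM$ with $\|b_k\|_\infty\le B$. Then
$$\sum_{k\ge0}\sum_{Q\in\cW_k}\tau\Big(\phi(a_Q^*a_Q)\,\phi\big((b_k)_Q(b_k)_Q^*\big)\Big)\le8\|a\|_2^2+16B(A+B)\sum_{k\ge0}\|b_{k+1}-b_k\|_1.$$
\end{corollary}

\begin{proof}
Choose $n$ with $b_k=0$ for $k\ge n$. By \eqref{eq:energy}, the left side is at most
$$\sum_{k=0}^n\big(\cE_{k+1}(a,b_k)-\cE_k(a,b_k)\big)\le\cE_{n+1}(a,0)+\sum_{k=1}^n\big(\cE_k(a,b_{k-1})-\cE_k(a,b_k)\big).$$
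Apply Proposition~\ref{pro:energy} to the first term and Lemma~\ref{lem:lip} to the others.
\end{proof}

The families $\cW_k$ are symmetric in the three coordinates. So the results of this section hold for the three resolutions taken in any order.

\section{Jump inequalities for products of unitaries}\label{sec:jump}

Throughout this section $a,b\in L^2$ are non-zero contractions and
$$\nu=\|a\|_2^2+\|b\|_2^2.$$
Our goal is Theorem~\ref{thm:unitary}. We first treat a model sum over Whitney cubes, and then the error made in passing to this model.

\subsection{Long variation}

For $x,y\in L^2\cap\cM$ let $\Delta(x,y)=\tau(\phi(x^*x)\phi(yy^*))$.

\begin{lemma}\label{lem:mixed}
Let $(u_j)_{j\ge0}$ and $(v_j)_{j\ge0}$ be non-increasing sequences tending to $0$, with $u_0=v_0=1$, $u_{j+1}\ge u_j/2$ and $v_{j+1}\ge v_j/2$. For contractions $x,y,z\in L^2$ put
$$\Delta^1_j=\Delta\Big(\frac x{u_j},\frac y{u_j}\Big),\qquad\Delta^2_j=\Delta\Big(\frac y{u_j},\frac z{v_j}\Big),\qquad\Delta^0_j=\Delta\Big(\frac z{v_j},\frac x{u_j}\Big).$$
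Then
$$|\tau(xyz)|\le10\sum_{j\ge0}u_j^2v_j\Big(\sqrt{\Delta^1_j\Delta^0_j}+\sqrt{\Delta^1_j\Delta^2_j}\Big)+10\sum_{j:\,v_{j+1}<v_j}u_j^2v_j\sqrt{\Delta^2_j\Delta^0_j}.$$
\end{lemma}

\begin{proof}
Let $x_j=x1_{[0,u_j]}(|x|)$, $y_j=y1_{[0,u_j]}(|y|)$ and $z_j=z1_{[0,v_j]}(|z|)$. Since $\tau(x_jy_jz_j)\to0$,
$$\tau(xyz)=\sum_{j\ge0}\tau\big((x_j-x_{j+1})y_jz_j+x_{j+1}(y_j-y_{j+1})z_j+x_{j+1}y_{j+1}(z_j-z_{j+1})\big).$$
Let $p$ and $p'$ be the spectral projections of $|x^*|$ and $|x|$ for the interval $(u_{j+1},u_j]$. Then $x_j-x_{j+1}=px_jp'$, so
$$\big|\tau\big((x_j-x_{j+1})y_jz_j\big)\big|\le u_j\|p'y_j\|_2\|z_jp\|_2.$$
By functional calculus, $p'\le5\phi(x^*x/u_j^2)$ and $y_jy_j^*\le2u_j^2\phi(yy^*/u_j^2)$. Thus $\|p'y_j\|_2^2\le10u_j^2\Delta^1_j$. In the same way $\|z_jp\|_2^2\le10v_j^2\Delta^0_j$. This bounds the first summand by $10u_j^2v_j(\Delta^1_j\Delta^0_j)^{1/2}$. The other two are estimated likewise, and the third vanishes if $v_{j+1}=v_j$.
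\end{proof}

\begin{theorem}\label{thm:long}
Let $s\ge\nu$. Let $(c_k)_{k\ge0}$ be a finitely supported sequence of contractions with $\sum_k\|c_{k+1}-c_k\|_1\le s$. Then, for any three resolutions,
$$\sum_{k\ge0}\sum_{Q\in\cW_k}|\tau(a_Qb_Qc_k)|\lesssim\sqrt{\nu s}.$$
\end{theorem}

\begin{proof}
Choose the integer $m\ge0$ with $4^m\le s/\nu<4^{m+1}$. Put
$$u_j=2^{-j},\qquad v_j=\min\{1,2^{(m-j)/2}\},$$
so that $u_j\le v_j$. For $Q\in\cW_k$ we apply Lemma~\ref{lem:mixed} to $a_Q$, $b_Q$ and $(c_k)_Q$. Let $\Sigma^i_j$ be the sum of the resulting numbers $\Delta^i_j$ over all $k$ and $Q$.

Proposition~\ref{pro:energy} with $l=0$ gives $\Sigma^1_j\le8\nu u_j^{-2}$. Next, apply Corollary~\ref{cor:moving} to $b/u_j$ and $(c_k/v_j)$, with the resolutions in the order $P^1,P^2,P^0$. Apply it also to $a^*/u_j$ and $(c_k^*/v_j)$, with the order $P^1,P^0,P^2$. In both cases $A=u_j^{-1}$ and $B=v_j^{-1}$, so
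$$\Sigma^2_j,\ \Sigma^0_j\le8\nu u_j^{-2}+32s\,u_j^{-1}v_j^{-2}.$$
By the Cauchy-Schwarz inequality, the sum in the theorem is at most a constant times
$$\sum_{j\ge0}\big(\nu v_j+\sqrt{\nu s}\,u_j^{1/2}\big)+\sum_{j\ge m}\Big(\nu v_j+s\frac{u_j}{v_j}\Big).$$
We have $\nu\sum_jv_j\lesssim\nu(m+1)\le\nu2^m\le\sqrt{\nu s}$. For $j\ge m$ we have $u_j/v_j=2^{-m}v_j$, and $s2^{-m}\le2\sqrt{\nu s}$. Since $\sum_{j\ge m}v_j\lesssim1$, the result follows.
\end{proof}

\subsection{Short variation}

We need an elementary estimate for sums in a Hilbert space. Let $J$ be a dyadic interval of level $k$ and let $(h_\eta)_{\eta\in J}$ be vectors. For $l,j\ge0$ put
$$\rho_l^2=\sum_{J'}\Big\|\sum_{\eta\in J'}h_\eta\Big\|^2,\qquad\varrho_j=\sum_{l\ge0}2^{-l/2}\rho_{j+l},$$
where $J'$ runs over the dyadic subintervals of $J$ of level $\max\{k-l,0\}$. We call $\gamma:J\to\C$ \emph{regular} if $|\gamma|\le1$ and $|\gamma(\eta)-\gamma(\eta')|\le2^{-k}|\eta-\eta'|$.

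\begin{lemma}\label{lem:hilbert}
Let $\gamma$ be regular, let $j\ge0$ be an integer and put $T=2^{j-k}$. Then
$$\Big\|\sum_{\eta\in J}\gamma(\eta)h_\eta\Big\|\lesssim\varrho_0,\qquad\frac1{2T}\int_{-T}^T\Big\|\sum_{\eta\in J}\gamma(\eta)e^{it\eta}h_\eta\Big\|^2dt\lesssim\varrho_j^2.$$
\end{lemma}

\begin{proof}
Let $\eta_d$ be the left endpoint of the dyadic interval of level $\max\{k-d,0\}$ which contains $\eta$. Write
$$\gamma(\eta)=\gamma(\eta_0)+\sum_{1\le d\le k}\big(\gamma(\eta_d)-\gamma(\eta_{d-1})\big).$$
The $d$-th term is constant on each of $2^d$ intervals and has modulus at most $2^{-d}$. It therefore contributes at most $2^{-d/2}\rho_d$, which proves the first estimate.

For the second we use a consequence of Parseval's identity. If a trigonometric polynomial has frequencies in $\delta\Z$, then its mean square over $[-T,T]$ is at most $1+\pi/(\delta T)$ times the sum of the squared norms of its coefficients. Put $\psi_t(\eta)=\gamma(\eta)e^{it\eta}$ and write
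$$\psi_t(\eta)=\psi_t(\eta_j)+\sum_{j<d\le k}\big(\psi_t(\eta_d)-\psi_t(\eta_{d-1})\big).$$
The first term gives a polynomial with $\delta T\ge1$. Its root mean square is $\lesssim\rho_j$. For the $d$-th term let $\delta=2^{k-d}$, so that $\delta T=2^{j-d}$. This term vanishes unless $\eta_d=\eta_{d-1}+\delta$, and then it equals
$$\big(\gamma(\eta_d)-\gamma(\eta_{d-1})\big)e^{it\eta_d}+(1-e^{-it\delta})\,\gamma(\eta_{d-1})e^{it\eta_d}.$$
Both $|\gamma(\eta_d)-\gamma(\eta_{d-1})|$ and $|1-e^{-it\delta}|$ are at most $2^{j-d}$, and the factor $1-e^{-it\delta}$ does not depend on $\eta$. So the root mean square of this contribution is $\lesssim2^{j-d}\,2^{(d-j)/2}\rho_d$. Summing over $d$ completes the proof.
\end{proof}

Let $X,Y,Z\in\cM$ be self-adjoint and put
$$F_r=e^{irX}a\,e^{irY}b\,e^{irZ}\qquad(r\in\R).$$
Suppose that their spectra are finite, with spectral projections $P^0_\xi,P^1_\eta,P^2_\zeta$. We then say that $\sum\kappa(\xi+\eta+\zeta)P^0_\xi aP^1_\eta bP^2_\zeta$ has \emph{symbol} $\kappa$. Thus $F_r$ has symbol $e^{ir\theta}$.

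\begin{theorem}\label{thm:cont}
Let $A_t=\frac1t\int_0^tF_r\,dr$ for $t>0$. Then $K_s(A)\lesssim\sqrt{\nu s}$ for all $s>0$.
\end{theorem}

\begin{proof}
For $s\le\nu$ this follows from \eqref{eq:trivial}, so let $s\ge\nu$. By lower semicontinuity we may replace $X$ by $\varepsilon\lfloor X/\varepsilon\rfloor$, and likewise $Y$ and $Z$. After rescaling time we may thus assume that the three spectra are finite subsets of $4\Z$. Their spectral projections are then resolutions.

The symbol of $A_t$ is $m(t\theta)$, where
$$m(u)=\int_0^1e^{iru}\,dr=\frac{e^{iu}-1}{iu}.$$
The terms with $\theta=0$ do not depend on $t$. By (W3), every other term belongs to exactly one cube of $\bigcup_k\cW_k$. Let $\Omega_i=(2^{i-1},2^i]$. Up to a constant we have $A_t=L_t+\sum_{j\in\Z}R^j_t$, where
$$L_t=\sum_{k:\,2^kt\le1}\ \sum_{Q\in\cW_k}a_Qb_Q$$
and $R^j$ is defined as follows. If $t\in\Omega_{j-k}$ for some $k\ge0$, then
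\begin{equation}\label{eq:Rj}
R^j_t=\sum_{Q\in\cW_k}\ \sum_{(\xi,\eta,\zeta)\in Q}\kappa_j(t,\theta)\,P^0_\xi aP^1_\eta bP^2_\zeta.
\end{equation}
Otherwise $R^j_t=0$. Here $\kappa_j=m(t\theta)-1$ for $j\le0$, and $\kappa_j=m(t\theta)$ for $j\ge1$. For each $t$ only finitely many $R^j_t$ are non-zero.

We first estimate $K_s(L)$. Let $t_0<\dots<t_n$ and let $c_1,\dots,c_n$ be $s$-admissible. Put $c_k'=c_i$ if $t_{i-1}\le2^{-k}<t_i$, and $c_k'=0$ if there is no such $i$. The sequence $(c_k')$ runs monotonically through some of the $c_i$, so it satisfies the hypothesis of Theorem~\ref{thm:long}. Moreover,
$$\sum_i\tau\big((L_{t_i}-L_{t_{i-1}})c_i\big)=-\sum_k\sum_{Q\in\cW_k}\tau(a_Qb_Qc_k').$$
Hence $K_s(L)\lesssim\sqrt{\nu s}$.

We claim that, for the intervals $(\Omega_{j-k})_{k\ge0}$ in Lemma~\ref{lem:smooth},
\begin{equation}\label{eq:claim}
S_0(R^j)\lesssim2^{-|j|}\sqrt\nu,\qquad S_1(R^j)\lesssim\sqrt\nu.
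\end{equation}
That lemma then gives $K_s(R^j)\lesssim2^{-|j|/2}\sqrt{\nu s}$, and the theorem follows.

Given $Q=I\times J\times L\in\cW_k$ and $(\xi,\zeta)\in I\times L$, consider the vectors
$$h_\eta=P^0_\xi aP^1_\eta bP^2_\zeta\in L^2\qquad(\eta\in J).$$
Vectors belonging to different pairs $(\xi,\zeta)$ are orthogonal. So Corollary~\ref{cor:square} and Minkowski's inequality give, for every $i\ge0$,
\begin{equation}\label{eq:rho}
\sum_{k\ge0}\ \sum_{Q\in\cW_k}\ \sum_{(\xi,\zeta)\in I\times L}\varrho_i^2\lesssim\nu.
\end{equation}
By the same orthogonality and (W1), we have for $t\in\Omega_{j-k}$
\begin{equation}\label{eq:orth}
\|R^j_t\|_2^2\le4\sum_{Q\in\cW_k}\ \sum_{(\xi,\zeta)\in I\times L}\Big\|\sum_{\eta\in J}\kappa_j(t,\theta)h_\eta\Big\|_2^2.
\end{equation}
The same holds for $t\,\partial_tR^j_t$ with $t\,\partial_t\kappa_j$ in place of $\kappa_j$. Note that $t$ is comparable to $|\Omega_{j-k}|$.

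Suppose that $j\le0$. We have $|m'|,|m''|\le1$, and $|t\theta|\le6\cdot2^j$ by (W2). So both $\kappa_j$ and $t\,\partial_t\kappa_j=t\theta\,m'(t\theta)$ are $O(2^j)$ times a regular function of $\eta$. The first estimate of Lemma~\ref{lem:hilbert}, together with \eqref{eq:rho} and \eqref{eq:orth}, gives $S_0(R^j)+S_1(R^j)\lesssim2^j\sqrt\nu$.

Suppose that $j\ge1$. By (W2), the function $\gamma(\eta)=2^k/(i\theta)$ is regular. We have
$$\kappa_j=\frac1{2^kt}\Big(e^{it(\xi+\zeta)}\gamma(\eta)e^{it\eta}-\gamma(\eta)\Big),\qquad t\,\partial_t\kappa_j=e^{it(\xi+\zeta)}e^{it\eta}-\kappa_j,$$
and $2^kt>2^{j-1}$. By Lemma~\ref{lem:hilbert}, the mean square of $\sum_\eta\kappa_jh_\eta$ over $\Omega_{j-k}$ is $\lesssim4^{-j}(\varrho_j^2+\varrho_0^2)$. That of $\sum_\eta(t\,\partial_t\kappa_j)h_\eta$ is $\lesssim\varrho_j^2+\varrho_0^2$. Now \eqref{eq:claim} follows from \eqref{eq:rho} and \eqref{eq:orth}.
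\end{proof}

\begin{theorem}\label{thm:unitary}
Let $U,V,W\in\cM$ be arbitrary unitaries and let
$$B_N=\frac1N\sum_{r=0}^{N-1}U^raV^rb\,W^r\qquad(N\ge1).$$
Then $K_s(B)\lesssim\sqrt{\nu s}$ for all $s>0$.
\end{theorem}

\begin{proof}
Write $U=e^{iX}$, $V=e^{iY}$ and $W=e^{iZ}$, where $X,Y,Z$ have spectra in $[0,2\pi]$. As before we may assume that the spectra are finite. The symbol $m_N(\theta)=\frac1N\sum_{r<N}e^{ir\theta}$ of $B_N$ is $2\pi$-periodic, and $m_N(\theta)m(\theta)=m(N\theta)$.

Fix a smooth function $\psi$ with compact support in $(-2\pi,2\pi)$ such that $\sum_{p\in\Z}\psi(\theta-2\pi p)=1$. Since $m$ does not vanish on this interval, $\psi/m$ is smooth and compactly supported. So $(\psi/m)(\theta)=\int h(v)e^{iv\theta}\,dv$ for some $h\in L^1(\R)$. For $\theta\in[0,6\pi]$ it follows that
$$m_N(\theta)=\sum_{p=0}^3\int_\R h(v)\,e^{iv(\theta-2\pi p)}\,m\big(N(\theta-2\pi p)\big)\,dv.$$
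Let $X_p=X-2\pi p$. Apart from the factor $h(v)$, the integrand represents the average $A_N$ formed with $X_p,Y,Z$ and the contractions $e^{ivX_p}ae^{ivY}$ and $be^{ivZ}$. Apply Theorem~\ref{thm:cont} to each of these averages and integrate.
\end{proof}

\section{Double recurrence}\label{sec:double}

From now on $\alpha$ and $\beta$ are commuting trace preserving automorphisms of $\cM$, and $M_N(a,b)$ is given by \eqref{eq:MN}.

\begin{theorem}\label{thm:jump}
There is an absolute constant $C$ with the following property. For all contractions $a,b\in L^2(\cM)$ and every $\lambda>0$ there is a sequence $(y_N)$ in $\cM$ satisfying \eqref{eq:jump}.
\end{theorem}

\begin{proof}
We may assume that $a,b\ne0$. The crossed product $\cM\rtimes\Z^2$ carries a normal, semi-finite, faithful trace which extends $\tau$. It contains commuting unitaries $u$ and $v$ which implement $\alpha$ and $\beta$. Hence
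\begin{equation}\label{eq:crossed}
\alpha^r(a)\beta^r(b)=u^r\,a\,(u^{-1}v)^r\,b\,v^{-r}.
\end{equation}
A sequence which is admissible in $\cM$ is admissible in the crossed product. So Theorem~\ref{thm:unitary} gives $K_s(M(a,b))\le C_0\sqrt{\nu s}$ in $\cM$, with an absolute constant $C_0$. Apply Lemma~\ref{lem:primal} with $s=C_0^2\nu\lambda^{-2}$.
\end{proof}

\begin{remark}
The power of $\lambda$ in \eqref{eq:jump} is optimal, already for commutative $\cM$, $b=1$ and $\beta=\mathrm{id}$. Let $\alpha$ be a rotation of the $n$-torus whose angles are very small and of very different sizes, and let $a=\frac12\prod_{j\le n}(1+in^{-1/2}\cos\vartheta_j)$. At suitable times the averages are uniformly close to the successive partial products. So on average they make about $n$ jumps of size about $n^{-1/2}$.
\end{remark}

Let $\cR(\cM)$ be the space of all $x\in L^2+\cM$ with $d(v;x)<\infty$ for every $v>0$. It contains $L^p$ for $2\le p<\infty$, and it equals $L^2$ if $\tau$ is finite. The following is our main result.

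\begin{theorem}\label{thm:main}
If $a,b\in\cR(\cM)$, then $M_N(a,b)$ converges bilaterally almost uniformly. If moreover $a$ is bounded, then $M_N(a,b)$ converges almost uniformly.
\end{theorem}

\begin{proof}
For $a,b\in L^2\cap\cM$ the averages are bounded in $\cM$. They converge a.u.\ by Theorem~\ref{thm:jump} and Lemma~\ref{lem:conv}.

For a projection $e$ define
$$p_e(x)=\sup_N\Big\|\frac1N\sum_{r<N}e\alpha^r(xx^*)e\Big\|_\infty^{1/2},\qquad q_e(x)=\sup_N\Big\|\frac1N\sum_{r<N}e\beta^r(x^*x)e\Big\|_\infty^{1/2}.$$
These are suprema of norms of rows and of columns, so they satisfy the triangle inequality. They are at most $\|x\|_\infty$, and they decrease when $e$ does. By \eqref{eq:CS},
\begin{equation}\label{eq:pq}
\|eM_N(x,y)e\|_\infty\le p_e(x)q_e(y),\qquad\|M_N(x,y)e\|_\infty\le\|x\|_\infty q_e(y).
\end{equation}
Let $a,b\in\cR(\cM)$ and put $a_i=a1_{(1/i,i]}(|a|)\in L^2\cap\cM$. Then $a-a_i$ is the sum of an operator of norm at most $1/i$ and an operator which tends to $0$ in $L^2$. Define $b_i$ in the same way.

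Fix $\varepsilon>0$ and pass to a subsequence along which the $L^2$ parts tend to $0$ fast enough. By Theorem~\ref{thm:Yeadon} and the first paragraph, an infimum of countably many projections gives a projection $e$ with $\tau(1-e)<\varepsilon$ and the following properties: $p_e(a-a_i)\to0$, $q_e(b-b_i)\to0$, and $(M_N(a_i,b_i)e)_N$ is Cauchy in $\cM$ for every $i$. In particular, $q_e(b)$ is finite and the numbers $p_e(a_i)$ are bounded for large $i$. By \eqref{eq:pq},
$$\sup_N\big\|e\big(M_N(a,b)-M_N(a_i,b_i)\big)e\big\|_\infty\le p_e(a-a_i)q_e(b)+p_e(a_i)q_e(b-b_i)\to0.$$
So $(eM_N(a,b)e)_N$ is Cauchy in $\cM$. If $a$ is bounded, then $\|a-a_i\|_\infty\to0$, and the second estimate in \eqref{eq:pq} shows that $(M_N(a,b)e)_N$ is Cauchy.
\end{proof}

For a finite trace, $\beta=\alpha^2$ and $p=q=4$, the next corollary answers the question of \cite{AET} on non-ergodic systems.

\begin{corollary}
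Let $1<p,q,r<\infty$ with $\frac1r=\frac1p+\frac1q$. If $a\in L^p(\cM)$ and $b\in L^q(\cM)$, then $M_N(a,b)$ converges in $L^r(\cM)$.
\end{corollary}

\begin{proof}
By H\"older's inequality and density we may assume that $a,b\in L^1\cap\cM$. The differences $z=M_N(a,b)-M_{N'}(a,b)$ are then bounded in $L^1\cap\cM$, and they tend to $0$ in measure as $N,N'\to\infty$. It remains to use $\|z\|_r^r\le\varepsilon^{r-1}\|z\|_1+\|z\|_\infty^rd(\varepsilon;z)$.
\end{proof}

We turn to symmetric spaces, in the notation of \cite{Dir}. Thus $p_E$ and $q_E$ are the Boyd indices of $E$, and $E^{(2)}$ is its $2$-convexification. The norm of a sequence $(x_N)$ in $E(\cM;l^\infty)$ is the infimum of $\|v\|_{E^{(2)}(\cM)}\|w\|_{E^{(2)}(\cM)}$ over all factorizations $x_N=vz_Nw$ with contractions $z_N$.

\begin{corollary}
Let $E$ be the K\"othe dual of a separable symmetric Banach function space on $\R_+$, with $1<p_E\le q_E<\infty$. If $a,b\in E^{(2)}(\cM)$, then $M_N(a,b)$ converges bilaterally almost uniformly and
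$$\|(M_N(a,b))_{N\ge1}\|_{E(\cM;l^\infty)}\lesssim_E\|a\|_{E^{(2)}(\cM)}\|b\|_{E^{(2)}(\cM)}.$$
\end{corollary}

\begin{proof}
By \cite[Lemma 4.5]{Dir}, $E(\cM)\subset L^p+L^q$ for some $1<p<q<\infty$. Hence $E^{(2)}(\cM)\subset\cR(\cM)$ and Theorem~\ref{thm:main} applies.

By \cite[Theorem 5.6]{Dir}, the ergodic averages of a positive $x\in E(\cM)$ have norm $\lesssim_E\|x\|_{E(\cM)}$ in $E(\cM;l^\infty)$. A factorization $vz_Nw$ of these averages shows that they are dominated by $\frac12(vv^*+w^*w)$. We thus find positive $w_1,w_2\in E(\cM)$, of norms $\lesssim_E\|aa^*\|_{E(\cM)}$ and $\lesssim_E\|b^*b\|_{E(\cM)}$, such that
$$\frac1N\sum_{r<N}\alpha^r(aa^*)\le w_1,\qquad\frac1N\sum_{r<N}\beta^r(b^*b)\le w_2\qquad(N\ge1).$$
Now $M_N(a,b)$ is the product of the row $(N^{-1/2}\alpha^r(a))_r$ and the column $(N^{-1/2}\beta^r(b))_r$. By polar decomposition, $M_N(a,b)=w_1^{1/2}z_Nw_2^{1/2}$ with contractions $z_N$.
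\end{proof}

\begin{remark}
For commutative $\cM$, H\"older's inequality extends Theorem~\ref{thm:main} to $L^p\times L^q$ with $\frac1p+\frac1q\le1$. This argument is not available for operators, and we do not know for which $p<2$ bilateral convergence persists. The theorem has no analogue for three factors, by the counterexamples in \cite{AET}.
\end{remark}

\section{The ergodic bilinear Hilbert transform}

Theorem~\ref{thm:long} has absolute values inside the sum, so it also applies to singular kernels. Put
$$H_N(a,b)=\sum_{0<|r|\le N}\frac{\alpha^r(a)\beta^r(b)}r.$$

\begin{theorem}
Let $a,b\in L^2(\cM)$ be contractions. For every $0<\lambda\le1$ there is a sequence $(y_N)$ in $\cM$ which satisfies \eqref{eq:jump} with $H_N$ in place of $M_N$. In particular, $H_N(a,b)$ converges bilaterally almost uniformly.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:primal} and~\ref{lem:conv} it suffices to show that $K_s(H(a,b))\lesssim\sqrt{\nu s}$ for $s\ge\nu$. We first prove this bound for
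$$G_t=\int_0^t(F_r-F_{-r})\,\frac{dr}r\qquad(t>0),$$
following the proof of Theorem~\ref{thm:cont}. We may again assume that the spectra are finite subsets of $4\Z$. The symbol of $G_t$ is $2i\Si(t\theta)$, where $\Si(u)=\int_0^uv^{-1}\sin v\,dv$. Let $\epsilon_Q$ be the sign of $\theta$ on $Q$. Then $(2i)^{-1}G_t=L_t+\sum_jR^j_t$, where now
$$L_t=\frac\pi2\sum_{k:\,2^kt>1}\ \sum_{Q\in\cW_k}\epsilon_Q\,a_Qb_Q$$
and $R^j$ is given by \eqref{eq:Rj}. Here $\kappa_j=\Si(t\theta)$ for $j\le0$, and $\kappa_j=\Si(t\theta)-\frac\pi2\epsilon_Q$ for $j\ge1$. In both cases $t\,\partial_t\kappa_j=\sin(t\theta)$. Theorem~\ref{thm:long} gives $K_s(L)\lesssim\sqrt{\nu s}$ as before.

For $j\le0$, both $\kappa_j$ and $t\,\partial_t\kappa_j$ are $O(2^j)$ times a regular function of $\eta$. For $j\ge1$, integration by parts gives
$$\kappa_j=-\frac{\cos(t\theta)}{t\theta}+\epsilon_Q\int_{t|\theta|}^\infty\frac{\cos v}{v^2}\,dv.$$
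The last term is $O(2^{-j})$ times a regular function of $\eta$. The first term and $\sin(t\theta)$ are handled by the second estimate of Lemma~\ref{lem:hilbert}. So \eqref{eq:claim} holds again, and $K_s(G)\lesssim\sqrt{\nu s}$.

To pass to discrete time, let
$$D_N=\sum_{0<|r|\le N}\frac1r\int_{-1/2}^{1/2}F_{r+v}\,dv.$$
We have $\|F_r\|_1\le\nu$, and $|r^{-1}-(r+v)^{-1}|\le r^{-2}$ for $|v|\le\frac12$. So the increments of $D_N-G_{N+1/2}$ have $L^1$-norm $O(\nu N^{-2})$. By \eqref{eq:trivial}, $K_s(D)\lesssim\sqrt{\nu s}$ for $s\ge\nu$.

The symbol of $D_N$ is $m_0(\theta)\sum_{0<|r|\le N}r^{-1}e^{ir\theta}$, where $m_0(\theta)=\int_{-1/2}^{1/2}e^{iv\theta}\,dv$ does not vanish on $(-2\pi,2\pi)$. The proof of Theorem~\ref{thm:unitary}, with $\psi/m_0$ in place of $\psi/m$, therefore gives the same bound for $\sum_{0<|r|\le N}r^{-1}U^raV^rb\,W^r$. We conclude with \eqref{eq:crossed}.
\end{proof}

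\end{document}
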